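\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[textwidth=165mm,textheight=245mm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx,enumitem}
\usepackage[authoryear,round]{natbib}

\setlist[enumerate]{nosep,leftmargin=1.9em}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BF}{\mathrm{BF}}
\newcommand{\env}{\mathrm{env}}
\newcommand{\KL}{\operatorname{KL}}

\title{Finite-sample validity of the Behrens--Fisher test}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Estimating the weights of a sum of Student ratios from the same data
changes its distribution. The Behrens--Fisher test treats these weights
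as fixed, and Robinson conjectured in 1976 that it is nevertheless
conservative. We prove the conjecture for all sample sizes, variances
and levels. For two samples, the inequality holds conditionally on the
maximal invariant of separate rotations of the error vectors, so
normality can be replaced by rotation symmetry. For normal data, it
holds for any number of samples and any linear combination of their
means. We also obtain a valid test that is strictly more powerful and
removes half of the leading deficit in size. For multivariate normal
samples, simultaneous Behrens--Fisher intervals have guaranteed
coverage when the covariance matrices are proportional. At the usual
levels they have it for arbitrary covariance matrices, once the sample
sizes exceed a threshold depending only on the dimension and the level.
\end{abstract}

\section{Introduction}

\citet{Behrens1929} and \citet{Fisher1935} proposed to compare the means
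of two normal populations with unrelated variances through
\begin{equation}\label{eq:BF-intro}
  p_{\BF}=\PP^*\bigl(|s_1T_1^*+s_2T_2^*|\ge |D|\bigr).
\end{equation}
Here $D$ is the difference of the sample means minus its hypothesized
value, and $s_1,s_2$ are the estimated standard errors of the two means.
The variables $T_1^*,T_2^*$ are independent Student variables with the
degrees of freedom of the two samples, and $\PP^*$ holds the data fixed.
The same quantity is a posterior tail probability \citep{Jeffreys1940}
and a generalized $p$-value \citep{TsuiWeerahandi1989}.
\citet{Bartlett1936} showed, with two observations in each sample, that
it is not uniform under the null hypothesis. Supported by numerical
calculations, \citet{Robinson1976} conjectured that the error is always
on the safe side, that is,
\begin{equation}\label{eq:conjecture}
  \PP(p_{\BF}\le\alpha)\le\alpha
\end{equation}
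under the null hypothesis, whatever the level, sample sizes and variances.

The difficulty is that $D=s_1T_1+s_2T_2$ for two independent Student
variables $T_1,T_2$, but each $s_j$ depends on $T_j$. Formula
\eqref{eq:BF-intro} ignores this dependence. The rejection probability
tends to $\alpha$ as one variance becomes negligible, and also as the
samples grow, so a proof of \eqref{eq:conjecture} cannot afford to lose
a constant.

Other tests for this problem have known guarantees. \citet{Scheffe1943}
obtained an exact test by pairing observations, at the price of
dependence on their order. \citet{MickeyBrown1966} justified a Student
reference with the smaller number of degrees of freedom, and
\citet{Banerjee1961} justified a weighted average of squared Student
quantiles. The calibration of \citet{Welch1947} is asymptotic. For
\eqref{eq:BF-intro} itself, large-sample expansions are available
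\citep{Fisher1941,GhoshKim2001}, and \citet{TangTsui2007} derived an
approximate form of \eqref{eq:conjecture}. A guarantee has also been
attributed to the general rules of \citet{Balch2012} for propagating
confidence statements; see the discussion in \citet{Fay2015}. Quantiles
of propagated confidence distributions do not keep their coverage in
general, however, as Remark~\ref{rem:propagation} shows. We know of no
earlier proof of \eqref{eq:conjecture}.

Our starting point is an idea of \citet{LiuWang2026}, who extended the
Cauchy identity of \citet{PillaiMeng2016} to weights computed from the
data. They condition on a maximal invariant of the rotations, after
which only uniform phases are random. Weights that depend on the
invariant alone then leave the reference law exact. We apply this
decomposition to the Behrens--Fisher weights. It gives
$s_j=R_j(\nu_j+T_j^2)^{-1/2}$, where $R_j$ is invariant and $\nu_j$ is
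the number of degrees of freedom. The unknown variances enter only
through $R_j$, which by itself does no harm. The other factor is an
explicit function of the phase, and we determine the sign of its effect.

The paper makes three contributions.
\begin{enumerate}
\item \emph{A proof of Robinson's conjecture.}
Inequality \eqref{eq:conjecture} holds strictly, and we prove it in two
stronger forms. For two samples it holds conditionally on the invariant
radii, under rotation symmetry alone. For normal data it holds for any
number of samples.
\item \emph{A valid test with greater power.}
An envelope of exact pivots gives a valid $p$-value that is almost
surely smaller than $p_{\BF}$. We compute the leading size deficits of
both tests and the gain in local power.
\item \emph{Simultaneous intervals for mean vectors.}
Weights selected from an invariant direction give finite-sample
coverage for multivariate samples with unequal covariance matrices,
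under conditions stated in Section~\ref{sec:multi}.
\end{enumerate}

\medskip
\textit{Notation}: A star marks an independent copy of a random
variable. We write $Z$ for a standard normal variable, $\varphi$ and
$\Phi$ for its density and distribution function, and
$z_\alpha=\Phi^{-1}(1-\alpha/2)$. The probability simplex in
$\mathbb R^k$ is $\mathcal S_k$. For $\pi\in\mathcal S_k$, factors and
terms with $\pi_j=0$ are omitted from weighted geometric means and from
$\KL(\pi,\pi')=\sum_j\pi_j\log(\pi_j/\pi_j')$. Throughout, $k\ge2$ and
$0<\alpha<1$.

\section{Conservative calibration with estimated weights}
\label{sec:calibration}

\subsection{Two samples under rotation symmetry}

We begin by separating each standard error into an invariant factor and
a phase factor. For $j=1,\ldots,k$, let
$\mathbf X_j=\mu_j\mathbf1+\mathbf G_j\in\mathbb R^{n_j}$, where
$\nu_j=n_j-1\ge1$ and $\PP(\mathbf G_j=\mathbf0)=0$. Assume that
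\begin{equation}\label{eq:rotation}
  (\mathbf O_1\mathbf G_1,\ldots,\mathbf O_k\mathbf G_k)
  \overset d=(\mathbf G_1,\ldots,\mathbf G_k)
  \quad\text{for all orthogonal }\mathbf O_1,\ldots,\mathbf O_k .
\end{equation}
Table~\ref{tab:examples} gives some models with this property. The
lengths of the error vectors form a maximal invariant, and we put
$\mathcal I=\sigma(\|\mathbf G_1\|,\ldots,\|\mathbf G_k\|)$.

\begin{table}[!htbp]
\centering
\caption{Error models satisfying \eqref{eq:rotation}.}
\label{tab:examples}
\small
\begin{tabularx}{\textwidth}{@{}p{0.22\textwidth}X@{}}
\toprule
Model & Errors\\
\midrule
Normal samples & $\mathbf G_j=\tau_j\mathbf Z_j$, with independent
standard normal vectors $\mathbf Z_j$ and constants $\tau_j>0$.\\[3pt]
Random scales & The same, with $(\tau_1,\ldots,\tau_k)$ an arbitrary
positive random vector independent of the $\mathbf Z_j$. Multivariate
Student and Cauchy errors are included.\\[3pt]
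Bounded errors & Independent $\mathbf G_j$, uniform on centred balls or
spheres. These are not mixtures of normal laws.\\
\bottomrule
\end{tabularx}
\end{table}

Fix nonzero constants $c_j$, let $\delta=\sum_jc_j\mu_j$, and consider
$H_0:\delta=\delta_0$. Define
\[
  D=\sum_{j=1}^kc_j\bar X_j-\delta_0,\qquad
  s_j^2=\frac{c_j^2}{n_j\nu_j}\sum_{i=1}^{n_j}(X_{ji}-\bar X_j)^2,\qquad
  T_j=\frac{c_j(\bar X_j-\mu_j)}{s_j}.
\]
With independent $T_j^*\sim t_{\nu_j}$, the Behrens--Fisher $p$-value is
\begin{equation}\label{eq:BF}
  p_{\BF}=\PP^*\Bigl(\Bigl|\sum_{j=1}^ks_jT_j^*\Bigr|\ge|D|\Bigr).
\end{equation}
The classical problem has $k=2$ and $c_1=-c_2=1$. Set
$R_j=|c_j|\,\|\mathbf G_j\|/\sqrt{n_j}$. The usual decomposition of the
sum of squares gives $R_j^2=s_j^2(\nu_j+T_j^2)$. Under $H_0$, therefore,
\begin{equation}\label{eq:weights}
  D=\sum_{j=1}^ks_jT_j,\qquad s_j=\frac{R_j}{(\nu_j+T_j^2)^{1/2}} .
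\end{equation}
The radii involve the unknown means. They are used in the analysis of
the test and are not needed to carry it out.

\begin{theorem}\label{thm:conditional}
Let $k=2$, and suppose that \eqref{eq:rotation} and $H_0$ hold. There is
a function $\beta_\alpha$, determined by $\alpha,\nu_1,\nu_2$, such that
\[
  \PP(p_{\BF}\le\alpha\mid\mathcal I)=\beta_\alpha(R_1/R_2)
  \quad\text{almost surely},
\]
and
\[
  \beta_\alpha(r)<\alpha\quad(0<r<\infty),\qquad
  \lim_{r\to0}\beta_\alpha(r)=\lim_{r\to\infty}\beta_\alpha(r)=\alpha .
\]
In particular $\PP(p_{\BF}\le\alpha)<\alpha$, and conjecture
\eqref{eq:conjecture} is true.
\end{theorem}

\begin{remark}
The mechanism is as follows. Given $\mathcal I$, the $T_j$ are
independent Student variables. A test based on $wT_1+T_2$ is exact for
every invariant weight $w$. The Behrens--Fisher test uses $W=s_1/s_2$
instead. Its excess rejection probability is a positively weighted
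integral of the covariances
\[
  \operatorname{Cov}\bigl(T_1,\mathbf1_{\{W>w\}}\mid wT_1+T_2=\ell\bigr),
  \qquad w,\ell>0 .
\]
The weight $W$ is not monotone along the conditioning line, since it
takes almost every one of its values at two points. A projective change
of variable turns the exchange of these points into a change of sign.
Averaging over the sign restores monotonicity and shows that no such
covariance is positive. Supplementary Section~\ref{supp:two} contains
the proof.
\end{remark}

\begin{remark}
When $\nu_1=\nu_2=1$, write $T_j=\tan\Theta_j$ with $\Theta_j$ uniform
on $(-\pi/2,\pi/2)$. The reference law is Cauchy with scale $s_1+s_2$.
If $R_1=R_2$, then $p_{\BF}=1-|\Theta_1+\Theta_2|/\pi$, and so
$\beta_\alpha(1)=\alpha^2$. The deficit can thus be large in very small
samples.
\end{remark}

\subsection{Any number of normal samples}

Under normality, the $k$ Student variables can be represented with a
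single numerator, and this permits a pointwise comparison with an exact
pivot. We use only the model
\begin{equation}\label{eq:normal}
  D=\delta-\delta_0+\sigma Z,\qquad s_j^2=\sigma_j^2U_j,\qquad
  \nu_jU_j\sim\chi^2_{\nu_j},\qquad \sigma^2=\sum_{j=1}^k\sigma_j^2,
\end{equation}
where $Z,U_1,\ldots,U_k$ are independent and all $\sigma_j>0$.
Independent normal samples satisfy it with
$\sigma_j^2=c_j^2\tau_j^2/n_j$. So do linear combinations of
coefficients from $k$ independent normal regressions with separate error
variances. Write $\pi_j^0=\sigma_j^2/\sigma^2$ for the unknown variance
shares. For $\pi\in\mathcal S_k$, define
\begin{equation}\label{eq:pivot}
  H_\pi(x)=\PP\Bigl(Z^2\Big/\prod_jU_j^{\pi_j}\ge x\Bigr),\qquad
  p_\pi=H_\pi\Bigl\{D^2\Big/\prod_j(s_j^2/\pi_j)^{\pi_j}\Bigr\}.
\end{equation}

\begin{theorem}\label{thm:several}
For all data with $D\ne0$ and $s_1,\ldots,s_k>0$,
\begin{equation}\label{eq:pointwise}
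  p_{\BF}>p_\pi\qquad\text{for every }\pi\in\mathcal S_k .
\end{equation}
Under \eqref{eq:normal} and $H_0$, the variable $p_{\pi^0}$ is uniform
on $(0,1)$. Moreover,
\[
  \PP(p_{\BF}\le\alpha)<\alpha,\qquad
  \sup_{\sigma_1,\ldots,\sigma_k}\PP(p_{\BF}\le\alpha)=\alpha .
\]
\end{theorem}

\begin{remark}
Inequality \eqref{eq:pointwise} comes from the weighted inequality
between arithmetic and geometric means, with the weights $\pi_j$. It
gives a second and shorter proof of \eqref{eq:conjecture}. The underlying
fact is that $\log\sigma^2$ is convex in the $\log\sigma_j^2$. It is
known that curvature of a parameter separates posterior probability from
confidence \citep{EfronTibshirani1998,Fraser2011}, and here the curvature
has one sign everywhere. By conditioning, the bound extends to the
random-scale models of Table~\ref{tab:examples}. We do not know whether
\eqref{eq:rotation} alone suffices when $k\ge3$.
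\end{remark}

Let $q_{\BF}=q_{\BF}(s_1,\ldots,s_k)$ be the upper $\alpha/2$ quantile
of $\sum_js_jT_j^*$. A change of sign of all errors preserves their law
and the $s_j$, so the two tails contribute equally to the rejection
probability. This gives the following statement about confidence limits.

\begin{corollary}\label{cor:interval}
Under the model of Theorem~\ref{thm:conditional} or
Theorem~\ref{thm:several}, put $\widehat\delta=D+\delta_0$. The interval
$\widehat\delta\pm q_{\BF}$ covers $\delta$ with probability greater
than $1-\alpha$. Each endpoint is a one-sided confidence limit with
coverage greater than $1-\alpha/2$.
\end{corollary}

\begin{remark}\label{rem:propagation}
Corollary~\ref{cor:interval} is not a general property of combining
exact one-sample confidence distributions through a monotone function.
For the parameter $\sigma^2$, the same construction gives as a lower
limit the $\alpha$ quantile of $\sum_js_j^2/U_j^*$. This limit exceeds
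$\sigma^2$ exactly when the left side of
\[
  \PP^*\Bigl(\sum_j\pi_j^0U_j/U_j^*\le1\Bigr)
  <\PP^*\Bigl\{\prod_j(U_j/U_j^*)^{\pi_j^0}\le1\Bigr\}
\]
is below $\alpha$. The strict inequality again compares an arithmetic
with a geometric mean. The right side is uniform, and both sides are
continuous and strictly decreasing in each $U_j$. The limit therefore
fails with probability greater than $\alpha$ at every parameter value.
\end{remark}

\section{A sharper procedure and its power}
\label{sec:power}

\subsection{The envelope test}

The exact $p$-value $p_{\pi^0}$ cannot be computed, because $\pi^0$ is
unknown. Maximizing over a nuisance parameter is a standard remedy; see
\citet{BergerBoos1994}. Put $t^2=D^2/\sum_js_j^2$ and
$\widehat\pi_j=s_j^2/\sum_is_i^2$, and define
\begin{equation}\label{eq:envelope}
  p_{\env}=\max_{\pi\in\mathcal S_k}p_\pi
  =\max_{\pi\in\mathcal S_k}
   H_\pi\bigl\{t^2e^{\KL(\pi,\widehat\pi)}\bigr\}.
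\end{equation}
The second form follows by taking $\sum_js_j^2$ out of the product in
\eqref{eq:pivot}. It refers Welch's statistic $t^2$ to every law
$H_\pi$, and discounts shares $\pi$ that are far from the estimated
ones. For two samples the maximization is over an interval.

\begin{corollary}\label{cor:envelope}
Under \eqref{eq:normal}, $p_{\env}<p_{\BF}$ almost surely. The test that
rejects when $p_{\env}\le\alpha$ has size $\alpha$, and its power is
strictly greater than that of the Behrens--Fisher test at every
alternative.
\end{corollary}

\subsection{Size deficit and local power}

We next measure the improvement in large samples. Let
\[
  \nu=\min_j\nu_j,\qquad
  J=\sum_{j=1}^k\frac{\pi_j^0(1-\pi_j^0)}{\nu_j},
\]
and let $\PP_h$ refer to \eqref{eq:normal} with
$\delta-\delta_0=h\sigma$.

\begin{theorem}\label{thm:expansion}
Fix $k$, $\alpha$ and $h$. As $\nu\to\infty$, uniformly in
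$\sigma_1,\ldots,\sigma_k$,
\begin{align}
 \PP_0(p_{\BF}\le\alpha)
   &=\alpha-2z_\alpha\varphi(z_\alpha)J+O(\nu^{-3/2}),
   \label{eq:sizeBF}\\
 \PP_0(p_{\env}\le\alpha)
   &=\alpha-z_\alpha\varphi(z_\alpha)J+O(\nu^{-3/2}),
   \label{eq:sizeenv}\\
 \PP_h(p_{\env}\le\alpha)-\PP_h(p_{\BF}\le\alpha)
   &=\tfrac12z_\alpha\{\varphi(z_\alpha-h)+\varphi(z_\alpha+h)\}J
     +O(\nu^{-3/2}).\label{eq:gain}
\end{align}
\end{theorem}

\begin{remark}
For two samples, the leading term in \eqref{eq:sizeBF} can be read from
the series of \citet{Fisher1941} and \citet{Welch1947}. We include it
for comparison with \eqref{eq:sizeenv}, which shows that the envelope
test recovers half of the unused level while remaining valid in every
finite sample.
\end{remark}

\section{Application to heterogeneous multivariate data}
\label{sec:multi}

Consider independent samples of sizes $n_j=\nu_j+1>m$ from
$\mathcal N_m(\boldsymbol\mu_j,\boldsymbol\Gamma_j)$, with unknown
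positive definite $\boldsymbol\Gamma_j$. Let
$\boldsymbol\delta=\sum_jc_j\boldsymbol\mu_j$ and
$\widehat{\boldsymbol\delta}=\sum_jc_j\bar{\mathbf X}_j$. Put
$\boldsymbol\Sigma_j=c_j^2\boldsymbol\Gamma_j/n_j$, and let
$\mathbf S_j$ be $c_j^2/n_j$ times the matrix of centred sums of squares
and products of sample $j$. Then
\begin{equation}\label{eq:wishart}
  \mathbf D=\widehat{\boldsymbol\delta}-\boldsymbol\delta
  \sim\mathcal N_m(\mathbf0,\boldsymbol\Sigma),\qquad
  \boldsymbol\Sigma=\sum_j\boldsymbol\Sigma_j,\qquad
  \mathbf S_j\sim\mathcal W_m(\nu_j,\boldsymbol\Sigma_j),
\end{equation}
and $\mathbf D,\mathbf S_1,\ldots,\mathbf S_k$ are independent.

Take independent $C_0\sim\chi^2_m$ and $C_j\sim\chi^2_{\nu_j-m+1}$, and
set $Y_j=C_0/C_j$. For $\mathbf v\in[0,\infty)^k$, let $Q(\mathbf v)$ be
the upper $\alpha$ quantile of $\sum_jv_jY_j$. The function $Q$ involves
no unknown parameters. It is continuous, positively homogeneous of
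degree one, and positive away from the origin. We study the intervals
\begin{equation}\label{eq:simultaneous}
  \mathbf a^\top\widehat{\boldsymbol\delta}\ \pm\
  Q(\mathbf a^\top\mathbf S_1\mathbf a,\ldots,
    \mathbf a^\top\mathbf S_k\mathbf a)^{1/2},
  \qquad \mathbf a\in\mathbb R^m .
\end{equation}
For $m=1$ they are the Behrens--Fisher intervals. With a single sample
they would be the intervals of \citet{RoyBose1953}.

\begin{theorem}\label{thm:multi}
Under \eqref{eq:wishart}, the intervals \eqref{eq:simultaneous} cover
$\mathbf a^\top\boldsymbol\delta$ simultaneously for all $\mathbf a$
with probability at least $1-\alpha$ in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The matrices $\boldsymbol\Sigma_j$ are proportional, with unknown
factors.
\item The matrices $\boldsymbol\Sigma_j$ are arbitrary and $Q$ is convex.
\end{enumerate}
In both cases the infimum of the coverage probability is $1-\alpha$.
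For arbitrary matrices, the coverage bound also holds when $Q$ is
replaced by any continuous, convex, positively homogeneous function
$\widetilde Q\ge Q$.
\end{theorem}

The convexity condition holds at the usual levels when the samples are
large enough.

\begin{proposition}\label{prop:convex}
Suppose that $\alpha<\PP(\chi^2_m>m+2)$, as is the case for all $m\ge2$
when $\alpha\le0.08$. There is a number $\nu_0$, depending only on $m$
and $\alpha$, such that $Q$ is convex for every $k$ whenever
$\min_j\nu_j\ge\nu_0$.
\end{proposition}

\begin{remark}
The proof of case (ii) again conditions on an invariant, in this case
the direction of $\boldsymbol\Sigma^{-1/2}\mathbf D$. Weights $w_j$
selected from this direction leave the law of $\sum_jw_jY_j$ exact, and
convexity provides one choice of weights that serves every $\mathbf a$.
Beyond the threshold $\nu_0$, the coverage bound has no error term. We
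have not computed $\nu_0$, and we do not settle the coverage of
\eqref{eq:simultaneous} for nonproportional matrices when $Q$ is not
convex.
\end{remark}

\section*{Supplementary material}
The supplement below proves the results of
Sections~\ref{sec:calibration}--\ref{sec:multi}, with one section for
each.

\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\thelemma}{S\arabic{lemma}}

\section{Conservative calibration with estimated weights}

\subsection{Two samples under rotation symmetry}
\label{supp:two}

The first lemma is the conditioning step. It is the averaging argument
that \citet{LiuWang2026} use for planar rotations, applied to the
orthogonal groups. Its one-sample form is classical; see
\citet{Efron1969}.

\begin{lemma}\label{lem:haar}
Under \eqref{eq:rotation}, the variables $T_1,\ldots,T_k$ are
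independent given $\mathcal I$, with conditional laws
$t_{\nu_1},\ldots,t_{\nu_k}$.
\end{lemma}

\begin{proof}
Let $\mathbf O_1,\ldots,\mathbf O_k$ be independent Haar orthogonal
matrices, independent of the data. By \eqref{eq:rotation} and Fubini's
theorem, $(\mathbf O_j\mathbf G_j)_j$ has the law of $(\mathbf G_j)_j$.
Given the data, the vectors $\mathbf O_j\mathbf G_j$ have lengths
$\|\mathbf G_j\|$ and independent uniform directions. Hence the
directions $\mathbf G_j/\|\mathbf G_j\|$ are independent and uniform
given $\mathcal I$. Each $T_j$ is a function of the $j$th direction.
Its law is therefore the same as for standard normal errors, which is
$t_{\nu_j}$.
\end{proof}

The second lemma supplies the sign.

\begin{lemma}\label{lem:regression}
Let $a,b,\ell>0$, and put $A(x)=a^2+x^2$ and $B(x)=b^2+(\ell-x)^2$.
Suppose that $X$ has density proportional to
$A(x)^{-(\nu_1+1)/2}B(x)^{-(\nu_2+1)/2}$. Then
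$\E\{X\mid A(X)/B(X)\}$ is a strictly increasing function of
$A(X)/B(X)$.
\end{lemma}

\begin{proof}
Write $N=\nu_1+\nu_2\ge2$. The density is $O(|x|^{-N-2})$, so $X$ is
integrable. The polynomial
\[
  x^2-\frac{\ell^2+b^2-a^2}{\ell}\,x-a^2
\]
equals $-a^2$ at $x=0$ and $-b^2$ at $x=\ell$. Its roots thus satisfy
\[
  x_-<0<\ell<x_+,\qquad x_-x_+=-a^2,\qquad
  (\ell-x_-)(\ell-x_+)=-b^2 .
\]
Let $\lambda=x_+-x_-$. Expanding in powers of $x$ and of $x-\ell$,
respectively, gives
\begin{align*}
 \lambda A(x)&=x_+(x-x_-)^2-x_-(x_+-x)^2,\\
 \lambda B(x)&=(x_+-\ell)(x-x_-)^2+(\ell-x_-)(x_+-x)^2 .
\end{align*}
Change the variable to $y=(x-x_-)/(x_+-x)$. Then
$x=x_-+\lambda y/(1+y)$ and $dx=\lambda(1+y)^{-2}dy$, while
\begin{equation}\label{eq:AB}
  A=\frac{\lambda(x_+y^2-x_-)}{(1+y)^2},\qquad
  B=\frac{\lambda\{(x_+-\ell)y^2+\ell-x_-\}}{(1+y)^2}.
\end{equation}
The ratio $A/B$ is a fractional linear function of $y^2$ with positive
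denominator and with determinant
$x_+(\ell-x_-)+x_-(x_+-\ell)=\ell\lambda>0$. It is therefore a strictly
increasing function of $|y|$.

Let $Y$ be the image of $X$ under this change of variable. By
\eqref{eq:AB}, its density is $|1+y|^N$ times a positive even function.
Given $|Y|=\tau$, the values $\tau$ and $-\tau$ have probabilities
proportional to $(1+\tau)^N$ and $|1-\tau|^N$. Hence
$\E(X\mid|Y|=\tau)=x_-+\lambda M(\tau)$, where
\[
  M(\tau)=\tau\,
  \frac{(1+\tau)^{N-1}-\operatorname{sgn}(1-\tau)|1-\tau|^{N-1}}
       {(1+\tau)^N+|1-\tau|^N}.
\]
For $0<\tau\le1$, put $v=(1-\tau)/(1+\tau)\in[0,1)$. Then
\[
  M(\tau)=\frac{(1-v)(1-v^{N-1})}{2(1+v^N)}.
\]
This is strictly decreasing in $v$. So $M$ is strictly increasing on
$(0,1]$, and $M(1)=1/2$. For $\tau>1$,
\[
  1-M(\tau)=\frac{(\tau+1)^{N-1}-(\tau-1)^{N-1}}{(\tau+1)^N+(\tau-1)^N}
  =M(1/\tau).
\]
Thus $M$ is strictly increasing on $(0,\infty)$, which proves the lemma.
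\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conditional}]
Condition on $\mathcal I$ and put $r=R_1/R_2$. By Lemma~\ref{lem:haar},
we may treat $r$ as a constant and $T_1,T_2$ as independent variables
with Student densities $f_1,f_2$. For $w\ge0$, let $L_w=wT_1+T_2$, with
distribution function $F_w$ and positive density $g_w$. For each fixed
$w$, the variable $\xi_w=F_w(L_w)$ is uniform on $(0,1)$. By
\eqref{eq:BF} and \eqref{eq:weights},
\[
  p_{\BF}=2\min(\xi_W,1-\xi_W),\qquad
  W=W(T_1,T_2)=r\Bigl(\frac{\nu_2+T_2^2}{\nu_1+T_1^2}\Bigr)^{1/2}.
\]
Changing the signs of both $T_j$ preserves $W$ and sends $\xi_W$ to
$1-\xi_W$. The conditional rejection probability is therefore
\begin{equation}\label{eq:beta}
  \beta_\alpha(r)=2\,\PP(\xi_W\ge1-\alpha/2).
\end{equation}

\emph{Step 1: varying the weight.}
For $w>0$, the pair $(T_1,L_w)$ has density $f_1(t)f_2(\ell-wt)$. Define
\[
  m_w(\ell)=\E(T_1\mid L_w=\ell)
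  =\frac1{g_w(\ell)}\int tf_1(t)f_2(\ell-wt)\,dt .
\]
For $(w,\ell)$ in a compact subset of $(0,\infty)\times\mathbb R$, we
have $f_2(\ell-wt)\le C(1+t^2)^{-1}$. We may therefore differentiate
$F_w(\ell)=\int f_1(t)F_0(\ell-wt)\,dt$ under the integral. This shows
that $F_w(\ell)$ is continuously differentiable in both arguments, with
$\partial_wF_w(\ell)=-g_w(\ell)m_w(\ell)$, a formula familiar from the
sensitivity analysis of quantiles \citep{Gourieroux2000}. By the chain
rule,
\begin{equation}\label{eq:velocity}
  \frac{d\xi_w}{dw}=g_w(L_w)\{T_1-m_w(L_w)\}.
\end{equation}
Since $\int f_2(\ell-wt)\,dt=1/w$, we also have
\begin{equation}\label{eq:fubini}
  \int|t-m_w(\ell)|f_1(t)f_2(\ell-wt)\,dt
  \le\frac2w\sup_t|tf_1(t)|<\infty .
\end{equation}

\emph{Step 2: the sign of the selection effect.}
For $w,\ell>0$, let
\begin{align*}
  \gamma(w,\ell)
  &=\int\{m_w(\ell)-t\}\mathbf1_{\{W(t,\ell-wt)>w\}}
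      f_1(t)f_2(\ell-wt)\,dt\\
  &=-g_w(\ell)\operatorname{Cov}
     \bigl(T_1,\mathbf1_{\{W>w\}}\mid L_w=\ell\bigr).
\end{align*}
Given $L_w=\ell$, the variable $X=wT_1$ has the law in
Lemma~\ref{lem:regression}, with $a^2=\nu_1w^2$ and $b^2=\nu_2$. In that
notation,
\[
  \{W>w\}=\{A(X)/B(X)<r^2\}.
\]
The covariance of $X$ with the indicator of this event does not change
when $X$ is replaced by $\E(X\mid A/B)$. It is then the covariance of a
strictly increasing and a nonincreasing function of $A/B$. Hence
$\gamma(w,\ell)\ge0$, with strict inequality whenever the event has
conditional probability strictly between zero and one.

Take $w_0=r(\nu_2/\nu_1)^{1/2}$, so that $a^2=r^2b^2$. Then $A/B<r^2$
near $x=0$ and $A/B>r^2$ near $x=\ell$. Consequently
\begin{equation}\label{eq:sign}
  \gamma(w,\ell)\ge0,\qquad\gamma(w_0,\ell)>0
  \qquad(w,\ell>0).
\end{equation}
The polynomial $A-r^2B$ is not identically zero, because $\ell>0$. The
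equation $W=w$ thus has at most two solutions on the conditioning line,
and dominated convergence shows that $\gamma$ is continuous.

For $1/2<u<1$, the quantile $F_w^{-1}(u)$ is positive and jointly
continuous in $(w,u)$. Define
\[
  \Delta(u)=\int_0^\infty\gamma\{w,F_w^{-1}(u)\}\,dw .
\]
By \eqref{eq:sign} and continuity, $\Delta$ is bounded below by a
positive constant in a neighbourhood of each point of $(1/2,1)$.

\emph{Step 3: integration over the weight.}
Let $\phi$ be smooth and nondecreasing on $[0,1]$, with $\phi'$
compactly supported in $(1/2,1)$. For $0<\epsilon<1$, put
$W_\epsilon=\min\{\max(W,\epsilon),1/\epsilon\}$. By
\eqref{eq:velocity},
\[
  \phi(\xi_{W_\epsilon})-\phi(\xi_\epsilon)
  =\int_\epsilon^{1/\epsilon}\mathbf1_{\{W>w\}}\phi'(\xi_w)\,
     g_w(L_w)\{T_1-m_w(L_w)\}\,dw .
\]
Take expectations, use the density of $(T_1,L_w)$, and substitute
$u=F_w(\ell)$. The same substitution and \eqref{eq:fubini} show that the
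integral converges absolutely. As $\xi_\epsilon$ is uniform, we obtain
\[
  \int_0^1\phi(u)\,du-\E\phi(\xi_{W_\epsilon})
  =\int_{1/2}^1\phi'(u)\int_\epsilon^{1/\epsilon}
     \gamma\{w,F_w^{-1}(u)\}\,dw\,du .
\]
Let $\epsilon\downarrow0$, using bounded convergence on the left and
monotone convergence on the right. After an integration by parts,
\[
  \int_{1/2}^1\phi'(u)\{1-u-\PP(\xi_W>u)\}\,du
  =\int_{1/2}^1\phi'(u)\Delta(u)\,du .
\]
Since $\phi'$ is an arbitrary nonnegative test function,
\begin{equation}\label{eq:deficit}
  \PP(\xi_W>u)=1-u-\Delta(u)
  \quad\text{for almost every }u\in(1/2,1).
\end{equation}
Let $u$ increase to $1-\alpha/2$ through values at which
\eqref{eq:deficit} holds. By Step 2, $\Delta(u)$ stays above a positive
constant. Hence $\PP(\xi_W\ge1-\alpha/2)<\alpha/2$, and
\eqref{eq:beta} gives $\beta_\alpha(r)<\alpha$.

Finally, as $r\to0$, we have $W\to0$ and $\xi_W\to F_0(T_2)$ almost
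surely. The limit is uniform, so $\beta_\alpha(r)\to\alpha$. Exchanging
the samples gives the limit as $r\to\infty$.
\end{proof}

\subsection{Any number of normal samples}

\begin{proof}[Proof of Theorem~\ref{thm:several}]
Write $T_j^*=Z_j^*/(U_j^*)^{1/2}$ with independent standard normal
$Z_j^*$. Conditioning on the $U_j^*$ shows that
\begin{equation}\label{eq:common}
  p_{\BF}=\PP^*\Bigl(Z^{*2}\sum_j\frac{s_j^2}{U_j^*}\ge D^2\Bigr).
\end{equation}
For $\pi\in\mathcal S_k$, the weighted arithmetic--geometric mean
inequality gives
\begin{equation}\label{eq:amgm}
  \sum_j\frac{s_j^2}{U_j^*}
  \ge\sum_{j:\pi_j>0}\pi_j\frac{s_j^2}{\pi_jU_j^*}
  \ge\frac{\prod_j(s_j^2/\pi_j)^{\pi_j}}{\prod_j(U_j^*)^{\pi_j}} .
\end{equation}
If some $\pi_j$ vanishes, the first inequality is strict. Otherwise,
equality in the second requires $U_1^*/U_2^*$ to take one prescribed
value, which has probability zero. For $D\ne0$, the function
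$v\mapsto\PP^*(Z^{*2}v\ge D^2)$ is strictly increasing. Inserting
\eqref{eq:amgm} into \eqref{eq:common} proves \eqref{eq:pointwise}.

Under $H_0$, we have $D^2=\sigma^2Z^2$ and $s_j^2/\pi_j^0=\sigma^2U_j$.
Thus
\[
  p_{\pi^0}=H_{\pi^0}\Bigl(Z^2\Big/\prod_jU_j^{\pi_j^0}\Bigr).
\]
This is a continuous survival function evaluated at a variable with
that law, so it is uniform.

For fixed $s_1,\ldots,s_k$, both $p_{\BF}$ and $p_\pi$ decrease
continuously and strictly from one to zero as $|D|$ increases. They
equal $\alpha$ at unique points $q_{\BF}$ and $q_\pi$, and
\eqref{eq:pointwise} gives $q_\pi<q_{\BF}$. Since $D$ is independent of
the $s_j$ and has a positive density,
\[
  \PP(p_{\BF}\le\alpha)=\PP(|D|\ge q_{\BF})
  <\PP(|D|\ge q_{\pi^0})=\alpha .
\]
If $\sigma_1$ is fixed and the other $\sigma_j$ tend to zero in
\eqref{eq:normal}, then $p_{\BF}$ converges almost surely to the Student
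$p$-value of $Z/U_1^{1/2}$. This limit is uniform, so the supremum is
$\alpha$.
\end{proof}

\section{A sharper procedure and its power}

\begin{proof}[Proof of Corollary~\ref{cor:envelope}]
For fixed $s_j>0$, the function $p_\pi$ is jointly continuous in
$(\pi,D)\in\mathcal S_k\times\mathbb R$. The maximum in
\eqref{eq:envelope} is therefore attained. As a function of $|D|$, it is
continuous and strictly decreasing, and it equals one at zero.
Theorem~\ref{thm:several} gives
\[
  p_{\pi^0}\le p_{\env}<p_{\BF}\qquad(D\ne0).
\]
The first inequality bounds the null rejection probability by $\alpha$.
The second shows that its supremum is $\alpha$, and that the critical
value of $|D|$ is strictly below $q_{\BF}$. At every parameter value,
$D$ is independent of the $s_j$ and has a positive density. The gain in
power is therefore strict.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
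Every remainder below is uniform over the simplex. Put $E_j=\log U_j$.
The cumulants of the logarithm of a gamma variable are polygamma
functions, and their standard expansions give
\[
  \E E_j=-\nu_j^{-1}+O(\nu^{-2}),\qquad
  \E E_j^2=2\nu_j^{-1}+O(\nu^{-2}),\qquad
  \E E_j^4=O(\nu^{-2}).
\]
Let $A_1(\pi)=\sum_j\pi_j/\nu_j$, $A_2(\pi)=\sum_j\pi_j^2/\nu_j$ and
$K_\pi(\mathbf e)=\log\sum_j\pi_j\exp(e_j)$. The derivatives of $K_\pi$
of orders one to three are bounded uniformly in $\pi$ and $\mathbf e$,
and
\[
  K_\pi(\mathbf e)=\sum_j\pi_je_j
   +\frac12\Bigl\{\sum_j\pi_je_j^2-\Bigl(\sum_j\pi_je_j\Bigr)^2\Bigr\}
   +O(\|\mathbf e\|^3).
\]
With $\mathbf E=(E_1,\ldots,E_k)$, it follows that
$\E|K_\pi(\pm\mathbf E)|^3=O(\nu^{-3/2})$ and, up to errors
$O(\nu^{-3/2})$,
\begin{equation}\label{eq:Kmoments}
  \E K_\pi(\mathbf E)=-A_2,\qquad
  \E K_\pi(-\mathbf E)=2A_1-A_2,\qquad
  \E K_\pi(\pm\mathbf E)^2=2A_2 .
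\end{equation}

Define $\psi_h(y)=\PP\{\log(Z+h)^2>y\}$, $y_0=2\log z_\alpha$ and
$\rho=\psi_0''(y_0)/\psi_0'(y_0)$. The function $\psi_h$ is strictly
decreasing and has bounded derivatives, with
\[
  \psi_h'(y_0)=-\tfrac12z_\alpha
     \{\varphi(z_\alpha-h)+\varphi(z_\alpha+h)\}.
\]
Suppose that $V$ is independent of $Z$, with $\E V=O(\nu^{-1})$ and
$\E|V|^3=O(\nu^{-3/2})$. The upper $\alpha$ quantile $y$ of
$\log Z^2+V$ satisfies
\[
  \alpha=\E\psi_0(y-V)
  =\psi_0(y)-\psi_0'(y)\E V+\tfrac12\psi_0''(y)\E V^2+O(\nu^{-3/2}).
\]
This first gives $y=y_0+O(\nu^{-1})$, and then
$y=y_0+\E V-\rho\,\E V^2/2+O(\nu^{-3/2})$.

By \eqref{eq:common}, the Behrens--Fisher test rejects when
$\log t^2\ge y_{\BF}(\widehat\pi)$, where $y_{\BF}(\pi)$ is this
quantile for $V=K_\pi(-\mathbf E)$. Let $y_{\mathrm{piv}}(\pi)$ be the
quantile for $V=-\sum_j\pi_jE_j$. Then
\[
  y_{\BF}=y_0+2A_1-(1+\rho)A_2+O(\nu^{-3/2}),\qquad
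  y_{\mathrm{piv}}=y_0+A_1-\rho A_2+O(\nu^{-3/2}).
\]
The envelope test rejects when $\log t^2$ is at least
\[
  y_{\env}(\widehat\pi)
  =\max_\pi\{y_{\mathrm{piv}}(\pi)-\KL(\pi,\widehat\pi)\}.
\]
Both $A_1$ and $A_2$ have Lipschitz constants $O(\nu^{-1})$, and
Pinsker's inequality states that
$\KL(\pi,\widehat\pi)\ge\|\pi-\widehat\pi\|_1^2/2$. Hence
$y_{\env}=y_{\mathrm{piv}}+O(\nu^{-3/2})$.

Under $\PP_h$, we have $\log t^2=\log(Z+h)^2-K_{\pi^0}(\mathbf E)$ and
$\widehat\pi=\nabla K_{\pi^0}(\mathbf E)$. In particular,
$\E\|\widehat\pi-\pi^0\|_1=O(\nu^{-1/2})$. For either critical function
$y$, the rejection probability is therefore
\begin{align*}
  \E\psi_h\{y(\widehat\pi)+K_{\pi^0}(\mathbf E)\}
  &=\E\psi_h\{y(\pi^0)+K_{\pi^0}(\mathbf E)\}+O(\nu^{-3/2})\\
  &=\psi_h(y_0)+\psi_h'(y_0)\{y(\pi^0)-y_0-A_2\}
    +\psi_h''(y_0)A_2+O(\nu^{-3/2}),
\end{align*}
by \eqref{eq:Kmoments}, with $A_2$ evaluated at $\pi^0$. Substituting
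the two critical functions and using $J=A_1(\pi^0)-A_2(\pi^0)$ gives
\eqref{eq:sizeBF}--\eqref{eq:gain}.
\end{proof}

\section{Application to heterogeneous multivariate data}

We use the following property of the Wishart law
\citep[Theorem~3.2.12]{Muirhead1982}. If
$\mathbf S\sim\mathcal W_m(\nu,\boldsymbol\Sigma)$, with $\nu\ge m$ and
$\boldsymbol\Sigma$ positive definite, then for every fixed
$\mathbf x\ne\mathbf0$,
\begin{equation}\label{eq:muirhead}
  \frac{\mathbf x^\top\boldsymbol\Sigma^{-1}\mathbf x}
       {\mathbf x^\top\mathbf S^{-1}\mathbf x}\sim\chi^2_{\nu-m+1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Put $\mathbf x_j=\boldsymbol\Sigma_j\boldsymbol\Sigma^{-1}\mathbf D$, so
that $\sum_j\mathbf x_j=\mathbf D$. Define
\[
  C_0=\mathbf D^\top\boldsymbol\Sigma^{-1}\mathbf D,\qquad
  \pi_j=\frac{\mathbf x_j^\top\boldsymbol\Sigma_j^{-1}\mathbf x_j}{C_0},
  \qquad
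  C_j=\frac{\mathbf x_j^\top\boldsymbol\Sigma_j^{-1}\mathbf x_j}
           {\mathbf x_j^\top\mathbf S_j^{-1}\mathbf x_j},\qquad
  Y_j=\frac{C_0}{C_j}.
\]
The $\pi_j$ are positive and sum to one. They are functions of the
direction
$\boldsymbol\theta=C_0^{-1/2}\boldsymbol\Sigma^{-1/2}\mathbf D$, which
is independent of $C_0\sim\chi^2_m$. Given $\mathbf D$, the variables
$C_1,\ldots,C_k$ are independent, with the laws in
\eqref{eq:muirhead}. Thus $(Y_1,\ldots,Y_k)$ is independent of
$\boldsymbol\theta$ and has the law used to define $Q$. For
$\mathbf a\in\mathbb R^m$, write
$v_j=\mathbf a^\top\mathbf S_j\mathbf a$. The Cauchy--Schwarz inequality
gives
\begin{equation}\label{eq:CS}
  (\mathbf a^\top\mathbf x_j)^2
  \le v_j\,\mathbf x_j^\top\mathbf S_j^{-1}\mathbf x_j=v_j\pi_jY_j .
\end{equation}

\emph{(i)} For proportional matrices, the $\pi_j$ are constants,
$\boldsymbol\Sigma_j=\pi_j\boldsymbol\Sigma$ and
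$\mathbf x_j=\pi_j\mathbf D$. By \eqref{eq:CS},
$v_j\ge(\mathbf a^\top\mathbf D)^2\pi_j/Y_j$. Therefore
\[
  \sum_jv_jY_j^*\ge(\mathbf a^\top\mathbf D)^2\prod_j(Y_j^*/Y_j)^{\pi_j}.
\]
Let $c$ be the upper $\alpha$ quantile of $\prod_jY_j^{\pi_j}$. Taking
quantiles under $\PP^*$ yields
$Q(\mathbf v)\ge(\mathbf a^\top\mathbf D)^2c/\prod_jY_j^{\pi_j}$. All
intervals thus cover on the event $\{\prod_jY_j^{\pi_j}\le c\}$, which
has probability $1-\alpha$.

\emph{(ii)} We treat any $\widetilde Q$ as in the last assertion, which
includes $\widetilde Q=Q$ when $Q$ is convex. The set
$\mathcal K=\{\mathbf v\in[0,\infty)^k:\widetilde Q(\mathbf v)\le1\}$ is
compact and convex, and contains a vector with positive entries. Let
$\mathbf w$ maximize $\sum_j\pi_j\log w_j$ over $\mathcal K$. The
maximizer has positive entries and is unique, so it depends continuously
on $\pi$. It is therefore a measurable function of $\boldsymbol\theta$.
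Differentiating along the segment from $\mathbf w$ to any
$\mathbf v\in\mathcal K$ gives $\sum_j\pi_jv_j/w_j\le1$. By homogeneity,
\[
  \sum_j\pi_jv_j/w_j\le\widetilde Q(\mathbf v)
  \qquad\text{for all }\mathbf v\in[0,\infty)^k .
\]
Combining this with \eqref{eq:CS} and the Cauchy--Schwarz inequality,
we find that for every $\mathbf a$,
\[
  (\mathbf a^\top\mathbf D)^2
  \le\Bigl\{\sum_j(v_j\pi_jY_j)^{1/2}\Bigr\}^2
  \le\Bigl(\sum_j\frac{\pi_jv_j}{w_j}\Bigr)\Bigl(\sum_jw_jY_j\Bigr)
  \le\widetilde Q(\mathbf v)\sum_jw_jY_j .
\]
All intervals cover on the event $\{\sum_jw_jY_j\le1\}$. Given
$\boldsymbol\theta$, the weights are fixed, the law of $(Y_j)_j$ is
unchanged, and $Q(\mathbf w)\le\widetilde Q(\mathbf w)\le1$. This event
therefore has probability at least $1-\alpha$.

For the infimum, take $\boldsymbol\Sigma_j=\epsilon\boldsymbol\Sigma_1$
for $j\ge2$, and let $\epsilon\to0$. Simultaneous coverage implies
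coverage at $\mathbf a=\mathbf S_1^{-1}\mathbf D$. For this vector,
$\mathbf a^\top\mathbf D=v_1$, and $\mathbf v$ converges in law to
$(Y_1,0,\ldots,0)$. By continuity and homogeneity of $Q$, the
probability of coverage at this vector tends to
$\PP\{Y_1\le Q(1,0,\ldots,0)\}=1-\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
Put $V_j=(\nu_j-m+1)/C_j$, and write $V(\mathbf b)=\sum_jb_jV_j$ for
$\mathbf b\in\mathbb R^k$. Rescaling the coordinates does not affect
convexity. We may therefore take $Q(\mathbf w)$ to be the upper $\alpha$
quantile of $C_0V(\mathbf w)$.

Assume that $\nu=\min_j\nu_j\ge m+9$. The inverse gamma variables $V_j$
then have shape at least five, so their kurtoses are bounded by an
absolute constant. They are independent. Separating the mean of
$V(\mathbf b)$ and expanding the fourth moment of the centred sum gives
\begin{equation}\label{eq:fourth}
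  \{\E V(\mathbf b)^4\}^{1/2}\le K\,\E V(\mathbf b)^2,
\end{equation}
with an absolute constant $K$.

Let $g$ be the $\chi^2_m$ density and $\kappa(v)=\PP(C_0v>1)$. With
$y=1/v$,
\[
  \kappa'(v)=y^2g(y)>0,\qquad
  \kappa''(v)=\tfrac12y^3g(y)(y-m-2).
\]
Both derivatives are bounded. Thus
$\Psi(\mathbf w)=\E\kappa\{V(\mathbf w)\}$ is twice continuously
differentiable on the open orthant, and
\begin{equation}\label{eq:implicit}
  \Psi\{\mathbf w/Q(\mathbf w)\}=\alpha,\qquad
  \mathbf w^\top\nabla\Psi(\mathbf w)>0 .
\end{equation}
By the implicit function theorem, $Q$ is twice continuously
differentiable there as well.

Let $y_\alpha$ be the upper $\alpha$ quantile of $\chi^2_m$. By
assumption $y_\alpha>m+2$, so $\kappa''\ge c_0>0$ on an open interval
$I$ containing $1/y_\alpha$. Minkowski's inequality shows that
$V(\mathbf w)/\sum_jw_j\to1$ in mean square as $\nu\to\infty$, uniformly
in $k$ and $\mathbf w$. Hence $Q(\mathbf w)/\sum_jw_j\to y_\alpha$
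uniformly, and $\PP\{V(\mathbf w)\notin I\}\to0$ uniformly over
$k$ and the set $\{Q=1\}$. By \eqref{eq:fourth} and the Cauchy--Schwarz
inequality,
\begin{align*}
  \mathbf b^\top\nabla^2\Psi(\mathbf w)\mathbf b
  &=\E\bigl[V(\mathbf b)^2\kappa''\{V(\mathbf w)\}\bigr]\\
  &\ge\Bigl[c_0-K(c_0+\|\kappa''\|_\infty)
        \PP\{V(\mathbf w)\notin I\}^{1/2}\Bigr]\E V(\mathbf b)^2 .
\end{align*}
The Hessian of $\Psi$ is therefore positive semidefinite on $\{Q=1\}$
when $\nu\ge\nu_0(m,\alpha)$.

Fix $\mathbf w$ in the open orthant with $Q(\mathbf w)=1$, and put
$q(t)=Q(\mathbf w+t\mathbf b)$ and
$\mathbf u(t)=(\mathbf w+t\mathbf b)/q(t)$. At $t=0$ we have
$\mathbf u''=-2q'\mathbf u'-q''\mathbf w$. Differentiating
$\Psi\{\mathbf u(t)\}=\alpha$ once gives
$\nabla\Psi(\mathbf w)^\top\mathbf u'=0$. Differentiating again gives
\[
  q''(0)\,\mathbf w^\top\nabla\Psi(\mathbf w)
  =\mathbf u'^\top\nabla^2\Psi(\mathbf w)\mathbf u'\ge0 .
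\]
By \eqref{eq:implicit}, $q''(0)\ge0$. Homogeneity makes $Q$ convex on
the open orthant, and continuity extends this to the closed orthant.

It remains to check the stated range of levels. Let $a=m/2\ge1$, and let
$G_a$ be a standard gamma variable with shape $a$. Integration by parts
gives
\[
  \PP(\chi^2_m>m+2)=\PP(G_a>a+1)
  =\PP(G_{a+1}>a+1)-\frac{(a+1)^{a+1}e^{-a-1}}{\Gamma(a+2)} .
\]
A variable with a log-concave density exceeds its mean with probability
at least $1/e$ \citep[Lemma~5.4]{LovaszVempala2007}. By Stirling's lower
bound, the subtracted term is at most $\{2\pi(a+1)\}^{-1/2}$. The
probability is thus at least $e^{-1}-(4\pi)^{-1/2}>0.08$.
\end{proof}

\end{document}
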